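\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\KL}{\mathcal{K}\ell}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\Ee}{\mathbf{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
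\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title{On weight one forms in arithmetic progressions with smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We pass the Selberg--Hooley exponent of distribution $2/3$, for individual smooth squarefree moduli, for every cusp form of weight one. More generally we pass the exponent $2/(d+1)$ for every Artin $L$-function of degree $d\geq 2$ whose Dirichlet twists are entire.
\end{abstract}

\maketitle

\section{Introduction}

Let
$$L(s)=\sum_{n\geq 1}\frac{\lambda(n)}{n^s},\qquad \Re s>1,$$
be an $L$-function of degree $d\geq 2$, with $\lambda(n)\ll n^{\eps}$, whose twists by Dirichlet characters are entire. Given a modulus $q$ and an integer $a$ coprime to $q$, we look for a bound
\begin{equation}\label{goal}
\sum_{\substack{n\leq X\\ n\equiv a\bmod q}}\lambda(n)\ll\frac{X^{1-\delta}}{q},\qquad\delta>0,
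\end{equation}
which is uniform in $a$ and allows $q$ to be a large power of $X$.

\subsubsection*{The exponent $2/(d+1)$}
The functional equations of the twists relate the sum in \eqref{goal} to
\begin{equation}\label{dual}
\frac{X}{q^{(d+1)/2}}\sum_{n\leq q^d/X}\ov{\lambda(n)}\Kl_d(an;q),
\end{equation}
where
$$\Kl_d(n;q)=q^{-(d-1)/2}\sum_{\substack{x_1,\dots,x_d\in(\Zz/q\Zz)^\times\\ x_1\cdots x_d=n}}e\Bigl(\frac{x_1+\cdots+x_d}{q}\Bigr).$$
With this convention $\Kl_d(n;q)=0$ when $(n,q)>1$. Estimating each term by the bounds of Weil and Deligne gives \eqref{goal} for $q\leq X^{2/(d+1)-\eps}$. For $d=2$ this is the exponent $2/3$ which Selberg and Hooley found for the divisor function $\tau$.

To go further one needs cancellation in \eqref{dual} when the sum has length $q^{(d-1)/2}$. For a cusp form on $\mathrm{GL}_2$ this length is $q^{1/2}$, the fourth root of the conductor of the twists. For comparison, the estimates of Fouvry, Kowalski and Michel \cite{FKM2} for prime moduli begin at $q^{3/4}$.

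\subsubsection*{Beyond this exponent}
Known improvements include the following.
\begin{itemize}
\item For $\tau$, Irving \cite{Irving} reached $2/3+1/246$ for smooth squarefree moduli; see also Wu and Xi \cite{WX}. Khan \cite{Khan} and Liu, Shparlinski and Zhang \cite{LSZ1} passed $2/3$ for prime powers. These proofs use the convolution $\tau=1\star1$.
\item In higher degree, convolutions are likewise used for $\tau_3$ in \cite{FrI}, for $1\star\lambda_f$ in \cite{KMS} and for $1\star\lambda_{\mathrm{sym}^2f}$ in \cite{KLM}.
\item On average over $q$, with $a$ fixed, moduli beyond $X^{2/3}$ were treated by Fouvry \cite{Fouvry}, Fouvry and Iwaniec \cite{FoI}, and Grimmelt and Merikoski \cite{GM}. The last paper points out that its method also applies to cusp forms.
\end{itemize}
To our knowledge, $2/3$ has not been passed, without averaging over $q$ or $a$, for any cusp form which is not dihedral. We do this here for all cusp forms of weight one, including those of tetrahedral, octahedral and icosahedral type. The moduli are squarefree and smooth, an integer being called \emph{$y$-smooth} if it has no prime factor larger than $y$.

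\subsubsection*{Artin representations}
Let $\rho$ be a continuous finite dimensional complex representation of $\mathrm{Gal}(\ov\Qq/\Qq)$, with Artin $L$-function $L(\rho,s)=\sum_n\lambda_\rho(n)n^{-s}$. By Brauer's theorem \cite{Brauer} there are number fields $F_j$ and Hecke characters $\psi_j$ of $F_j$, of finite order, such that
\begin{equation}\label{brauer}
\rho=\sum_j\pm\Ind_{F_j}^{\Qq}\psi_j
\end{equation}
as virtual representations. We say that $\rho$ has \emph{complexity at most $D$} if this can be arranged with $\sum_j[F_j:\Qq]\leq D$. This property is preserved by complex conjugation and by twisting with a Dirichlet character.

The first theorem gives cancellation in sums of the shape \eqref{dual} whose length is an arbitrarily small power of $q$. It does not assume that $L(\rho,s)$ is holomorphic.

\begin{theorem}\label{short}
Let $D\geq1$ and $0<\theta\leq1$. There exists $\eta=\eta(D,\theta)\in(0,1/4]$ with the following property. Let $\rho$ be an Artin representation of complexity at most $D$, let $d\geq2$, and let $q$ be squarefree and $q^\eta$-smooth. For each prime $p\mid q$ let $a_p\in\Fp^\times$, and let $K_p:\Fp\to\Cc$ satisfy
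\begin{equation}\label{Kp}
K_p(0)=0,\qquad |K_p(x)-\Kl_d(a_px;p)|\leq\frac{d+1}{p}\quad(x\in\Fp).
\end{equation}
Put $K(n)=\prod_{p\mid q}K_p(n)$. Then for $N\geq q^\theta$ and $\eps>0$ we have
$$\sum_{n\leq N}\lambda_\rho(n)K(n)\ll N^{1+\eps}q^{-\eta},$$
with an implied constant depending only on $\rho,d,D,\theta$ and $\eps$.
\end{theorem}

\begin{remark}
By the Chinese Remainder Theorem one may take $K(n)=\Kl_d(an;q)$ for $(a,q)=1$. The error allowed in \eqref{Kp} accommodates sums over primitive characters.
\end{remark}

The second theorem is the resulting exponent of distribution.

\begin{theorem}\label{level}
Let $d\geq2$ and $D\geq 1$. There exists $\delta=\delta(d,D)>0$ with the following property. Let $\rho$ be an Artin representation of dimension $d$ and complexity at most $D$, such that $L(\rho\otimes\chi,s)$ is entire for every Dirichlet character $\chi$. Then
$$\sum_{\substack{n\leq X\\ n\equiv a\bmod q}}\lambda_\rho(n)\ll_{\rho,D}\frac{X^{1-\delta}}{q}$$
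for $X\geq1$, for every squarefree $X^\delta$-smooth modulus $q\leq X^{\frac2{d+1}+\delta}$, and for every $a$ coprime to $q$.
\end{theorem}

In dimension two the complexity is uniformly bounded, and we obtain the following unconditional result.

\begin{corollary}\label{weightone}
There is an absolute constant $\delta>0$ with the following property. Let $f=\sum_{n\geq 1}\lambda_f(n)e(nz)$ be a holomorphic cusp form of weight one for $\Gamma_1(M)$, with $M\geq 1$ arbitrary. Then
$$\sum_{\substack{n\leq X\\ n\equiv a\bmod q}}\lambda_f(n)\ll_f\frac{X^{1-\delta}}{q}$$
for $X\geq 1$, for every squarefree $X^\delta$-smooth modulus $q\leq X^{2/3+\delta}$, and for every $a$ coprime to $q$.
\end{corollary}

\begin{remark}
The hypothesis of Theorem \ref{level} is known in other cases. By Langlands and Tunnell \cite{Langlands,Tunnell} it holds for even tetrahedral and octahedral representations, which correspond to Maass forms of eigenvalue $1/4$. By Gelbart and Jacquet \cite{GJ} it holds for the symmetric square of an icosahedral form of weight one. This gives cusp forms on $\mathrm{GL}_3$, not induced from Hecke characters, with exponent of distribution larger than $1/2$ for our moduli.
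\end{remark}

\begin{remark}
The value of $\delta$ given by the proof is explicit but extremely small. The argument depends on \eqref{brauer} and on the smoothness of $q$. It proves nothing for prime moduli, nor for non-dihedral forms of weight at least two.
\end{remark}

\begin{remark}
By \eqref{brauer}, $L(\rho,s)$ is a quotient of products of Hecke $L$-functions. We remove the denominator by an identity of Vaughan's type \cite{Vaughan}, which leaves bilinear sums and sums over the ideals of the fields $F_j$. These fields may have degree much larger than $d$, so that the ideals correspond to lattice points in a very small region. Factoring $q$ into many pieces compensates for this.

The differencing is the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR}, which Irving \cite{Irving} applied to Kloosterman sums. We express it through Gowers norms, which were estimated for trace functions in \cite{FKM1}. Very short sums of Kloosterman sums over primes, to prime power moduli, were treated by bilinear methods in \cite{LSZ2}.
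\end{remark}

\section{Proof of Theorem \ref{short}}

We set
\begin{equation}\label{params}
\gamma=\frac{\theta}{6D^2+12},\qquad y=q^\gamma,\qquad k=\lceil2/\gamma\rceil,\qquad\kappa=2^{-k-1},\qquad\eta=\frac{\gamma\kappa}{4},
\end{equation}
and we may assume that $q>1$.

\begin{notation}
In this section $A\lesssim B$ means that $A\ll N^\eps B$ for every $\eps>0$, the constant depending only on $\rho,d,D,\theta,\eps$. The symbol $\Ee$ denotes an average.
\end{notation}

Since $q\leq N^{1/\theta}$, we have $C^{\omega(q)}\lesssim1$ for any constant $C$. Deligne's bound $|\Kl_d(x;p)|\leq d$ therefore gives $\|K\|_\infty\lesssim1$.

\subsection{Factoring the modulus}
The prime factors of $q$ are at most $y^{1/2}$. Multiply them together one at a time, starting a new product whenever the current one exceeds $y^{1/2}$. This happens at least once and fewer than $2/\gamma$ times. After adding factors equal to $1$, we obtain
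$$q=q_0q_1\cdots q_k,\qquad y^{1/2}<q_0\leq y,\qquad q_1,\dots,q_k\leq y.$$
Let $\mcH$ be the multiset
$$\mcH=\{h_1q_1+\cdots+h_kq_k:\ 1\leq h_1,\dots,h_k\leq q_0\}.$$
Its elements lie in $[1,ky^2]$.

The Gowers norm of a function $\Phi$ on a finite abelian group $G$ is defined by
$$\|\Phi\|_{U^k}^{2^k}=\Ee_{t\in G^k}\ \Ee_{x\in G}\prod_{\omega\in\{0,1\}^k}\mathcal{C}^{|\omega|}\Phi(x+\omega\cdot t),$$
where $\mathcal C$ is complex conjugation. As $k\geq2$, this is a norm. It is invariant under translation and is at most $\|\Phi\|_\infty$.

\begin{lemma}\label{vdc}
Let $\Phi=\prod_{p\mid q}\Phi_p$, where $\Phi_p:\Zz\to\Cc$ is $p$-periodic. For every $n\in\Zz$,
$$\Bigl|\Ee_{h\in\mcH}\Phi(n+h)\Bigr|\leq\prod_{p\mid q_0}\|\Phi_p\|_{U^k(\Fp)}\prod_{p\mid q/q_0}\|\Phi_p\|_\infty.$$
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\|\Phi_p\|_\infty=1$ for $p\mid q/q_0$. Put $\Phi^{(i)}=\prod_{p\mid q_i}\Phi_p$. For $i\geq1$, the value $\Phi^{(i)}(n+h_1q_1+\cdots+h_kq_k)$ does not depend on $h_i$. We apply the Cauchy--Schwarz inequality $k$ times. The $i$-th application removes all copies of $\Phi^{(i)}$ and replaces $h_i$ by two variables $h_{i,0},h_{i,1}$. This gives
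$$\Bigl|\Ee_{h\in\mcH}\Phi(n+h)\Bigr|^{2^k}\leq\Ee_{(h_{i,0},h_{i,1})_{i}}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Phi^{(0)}\Bigl(n+\sum_{i=1}^kh_{i,\omega_i}q_i\Bigr).$$
Put $x=n+\sum_ih_{i,0}q_i$ and $t_i=(h_{i,1}-h_{i,0})q_i$. Since $q_1,\dots,q_k$ are invertible modulo $q_0$, the point $(x,t)$ is uniformly distributed in $(\Zz/q_0\Zz)^{k+1}$. The right hand side is thus $\|\Phi^{(0)}\|_{U^k(\Zz/q_0\Zz)}^{2^k}$, which factors over the primes dividing $q_0$.
\end{proof}

\subsection{The complete sums}
We use the following facts, due to Deligne and Katz \cite[Thms. 4.1.1, 7.4.1, 11.1]{Katz}. For odd $p$, the function $(-1)^{d-1}\Kl_d(\cdot;p)$ on $\Fp^\times$ is the trace function of a lisse sheaf $\KL_d$ on $\mathbf G_{m,\Fp}$, of rank $d$ and pure of weight $0$, such that
\begin{itemize}
\item the local monodromy at $0$ is tame, unipotent and non-trivial;
\item all the slopes at $\infty$ are equal to $1/d$;
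\item the geometric monodromy group is $\mathrm{SL}_d$ or $\mathrm{Sp}_d$.
\end{itemize}

\begin{lemma}\label{gowers}
Let $p\mid q$, and let $\Phi$ be one of the following functions on $\Fp$:
\begin{enumerate}
\item $\Phi(x)=K_p(P(x))$, where $P\in\Fp[x]$ and $1\leq\deg P\leq D$;
\item $\Phi(x)=K_p(m_1x)\ov{K_p(m_2x)}$, where $m_1,m_2\in\Fp^\times$ are distinct.
\end{enumerate}
Then $\|\Phi\|_{U^k}\ll p^{-\kappa}$, with a constant depending only on $d,D$ and $k$.
\end{lemma}

\begin{proof}
We may assume that $p$ is large in terms of $d,D,k$. By \eqref{Kp} and the triangle inequality we may replace $K_p$ by $\Kl_d(a_p\,\cdot\,;p)$, and after rescaling $P$ or $m_1,m_2$ we may take $a_p=1$. Up to sign, $\Phi$ is then the trace function, extended by zero, of
$$\mcF=P^*\KL_d\qquad\text{or}\qquad\mcF=[\times m_1]^*\KL_d\otimes[\times m_2]^*\KL_d^\vee.$$
This sheaf is lisse and pure of weight $0$ on $\Aa^1\smallsetminus S$, where $S\subset\ov{\mathbf F}_p$ is the set of roots of $P$ in case (1), and $S=\{0\}$ in case (2). Its rank and its Swan conductors are bounded in terms of $d$ and $D$.

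We claim that \emph{every geometrically irreducible constituent of $\mcF$ is ramified at some point of $S$.}

In case (1), pulling back by $P$ replaces the geometric fundamental group by a subgroup of finite index. The geometric monodromy group, being connected, does not change, so $\mcF$ is geometrically irreducible. The inertia group at $0$ has infinite image on $\KL_d$, so $\mcF$ is ramified at every root of $P$.

In case (2), suppose that a constituent $\mathcal E$ is unramified at $0$. It extends to a lisse sheaf on $\Aa^1$ whose slopes at $\infty$ are at most $1/d<1$. The Grothendieck--Ogg--Shafarevich formula gives
$$\chi_c(\Aa^1_{\ov{\mathbf F}_p},\mathcal E)=\operatorname{rank}\mathcal E-\operatorname{Swan}_\infty\mathcal E>0.$$
Hence $H^2_c\neq0$ and $\mathcal E$ is trivial. It follows that $[\times m_1]^*\KL_d$ and $[\times m_2]^*\KL_d$ are geometrically isomorphic, so that their trace functions differ by a constant factor of modulus $1$. This contradicts the relation
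$$\sum_{x\in\Fp^\times}\Kl_d(b_1x;p)\ov{\Kl_d(b_2x;p)}=p\,\mathbf 1_{b_1=b_2}+O(1)\qquad(b_1,b_2\in\Fp^\times),$$
which follows from Plancherel's formula on $\Fp^\times$ and the size of Gauss sums. The claim is proved.

For all but $O(p^{k-1})$ of the $t\in\Fp^k$, none of the $\omega\cdot t$ with $\omega\neq0$ lies in $S-S$. For such $t$ the function
$$x\mapsto\prod_{\omega\neq0}\mathcal C^{|\omega|}\Phi(x+\omega\cdot t)$$
is, up to sign, the trace function of a sheaf $\mcG$ of bounded conductor which is lisse and pure of weight $0$ on an open set containing $S$. By the claim there is no non-zero geometric morphism $\mcF\to\mcG^\vee$. Thus $H^2_c(\mcF\otimes\mcG)=0$ on the open set where both sheaves are lisse. Deligne's theorem \cite{Deligne} (see \cite[Prop. 1.1]{FKM3}) now gives
$$\sum_{x\in\Fp}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Phi(x+\omega\cdot t)\ll p^{1/2}.$$
Bounding the remaining $t$ trivially, we obtain $\|\Phi\|_{U^k}^{2^k}\ll p^{-1/2}$.
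\end{proof}

\subsection{Sums over ideals}
We fix a decomposition \eqref{brauer} with $\sum_j[F_j:\Qq]\leq D$, and put $Y_0=y^{3D}$.

\begin{proposition}\label{typeI}
Let $(F,\psi)$ be one of the pairs $(F_j,\psi_j)$. For every integer $m\geq1$ and every $Y\geq Y_0$,
$$\sum_{\Nr\mathfrak a\leq Y}\psi(\mathfrak a)K(m\Nr\mathfrak a)\lesssim Yy^{-\kappa/2},$$
where $\mathfrak a$ runs over the non-zero integral ideals of $F$.
\end{proposition}

\begin{proof}
The sum vanishes unless $(m,q)=1$, which we assume. Let $g=[F:\Qq]\leq D$ and let $\mathfrak f$ be the conductor of $\psi$. It is enough to bound the sum of $K(m\Nr\mathfrak a)$ over one narrow ray class modulo $\mathfrak f$.

Fix an integral ideal $\mathfrak c$ in the inverse class. The ideals of our class are the $\alpha\mathfrak c^{-1}$, where $\alpha\neq 0$ is totally positive and belongs to
$$\Lambda=\{\alpha\in\mathfrak c:\ \alpha\equiv1\bmod\mathfrak f\}.$$
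This set is a coset of the lattice $\mathfrak c\mathfrak f\subset F\otimes\Rr$. The usual choice of a fundamental domain for the units \cite[Ch. VI, \S3]{Lang} provides a bounded set $\mathcal D\subset F\otimes\Rr$ and an integer $w\geq1$, both independent of $Y$, with the following properties. The boundary of $\mathcal D$ is covered by finitely many Lipschitz images of $[0,1]^{g-1}$, and $\alpha\mapsto\alpha\mathfrak c^{-1}$ is a $w$-to-one map from
$$\mathcal A=\Lambda\cap Y^{1/g}\mathcal D$$
onto the set of integral ideals of norm at most $Y$ in our class. We therefore have to bound $\sum_{\alpha\in\mathcal A}\Psi(\alpha)$, where
$$\Psi(\alpha)=K\bigl(m\Nr_{F/\Qq}(\alpha)/\Nr\mathfrak c\bigr)\qquad(\alpha\in\Lambda).$$

The rational integer $c=\Nr(\mathfrak c\mathfrak f)$ lies in $\mathfrak c\mathfrak f$, so translation by $ch$ preserves $\Lambda$ for all $h\in\Zz$. For $h\in\mcH$, the symmetric difference of $\mathcal A$ and $\mathcal A+ch$ lies within distance $O(y^2)$ of the boundary of $Y^{1/g}\mathcal D$. As $Y^{1/g}\geq y^3$, it has $O(y^2Y^{1-1/g})=O(Y/y)$ elements. Hence
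\begin{equation}\label{shifted}
\sum_{\alpha\in\mathcal A}\Psi(\alpha)=\sum_{\alpha\in\mathcal A}\ \Ee_{h\in\mcH}K(mP_\alpha(h))+O(\|K\|_\infty Y/y),\qquad P_\alpha(x)=\frac{\Nr_{F/\Qq}(\alpha+cx)}{\Nr\mathfrak c}.
\end{equation}

The polynomial $P_\alpha$ has integer coefficients. Indeed $\Nr\mathfrak c$ divides $\Nr_{F/\Qq}(\alpha)$, and the other coefficients of $\Nr_{F/\Qq}(\alpha+cx)$ are multiples of $c$. The leading coefficient of $P_\alpha$ is $c^g/\Nr\mathfrak c$, so $mP_\alpha$ has degree $g$ modulo every prime $p\mid q$ with $p\nmid c$.

We apply Lemma \ref{vdc} with $\Phi_p(x)=K_p(mP_\alpha(x))$. For the primes $p\mid q_0$ we use Lemma \ref{gowers}(1) if $p\nmid c$, and the trivial bound if $p\mid c$. Uniformly in $\alpha$, the average in \eqref{shifted} is then $\lesssim q_0^{-\kappa}\leq y^{-\kappa/2}$. Since $|\mathcal A|\ll Y$, the proposition follows.
\end{proof}

\subsection{Bilinear sums}
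We put $U=y^3$.

\begin{proposition}\label{typeII}
For any complex numbers $\alpha_m,\beta_n$ of modulus at most $1$,
$$\sum_{\substack{m,n>U\\ mn\leq N}}\alpha_m\beta_nK(mn)\lesssim Ny^{-\kappa/4}.$$
\end{proposition}

\begin{proof}
It is enough to bound the part $\Sigma$ of the sum in which $M<m\leq2M$, where $M\geq U$ and $L:=N/M\geq U$. The Cauchy--Schwarz inequality in $n$ gives
$$|\Sigma|^2\leq L\sum_{\substack{M<m_1,m_2\leq2M\\(m_1m_2,q)=1}}\Bigl|\sum_{n\leq N/\max(m_1,m_2)}K(m_1n)\ov{K(m_2n)}\Bigr|.$$
Replacing $n$ by $n+h$ in the summand and averaging over $h\in\mcH$ changes the inner sum by an amount $\lesssim y^2$. We then apply Lemma \ref{vdc}, together with Lemma \ref{gowers}(2) at the primes $p\mid q_0$ which do not divide $m_1-m_2$. The inner sum is
$$\lesssim L\Bigl(\frac{(m_1-m_2,q_0)}{q_0}\Bigr)^\kappa+y^2.$$
Since $M\geq q_0$, each $l\mid q_0$ divides $m_1-m_2$ for $O(M^2/l)$ pairs. Thus the sum of $(m_1-m_2,q_0)^\kappa$ over all pairs is $\lesssim M^2$, and
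$$|\Sigma|^2\lesssim N^2\bigl(q_0^{-\kappa}+y^2/L\bigr)\lesssim N^2y^{-\kappa/2}.\qedhere$$
\end{proof}

\subsection{Conclusion}
By \eqref{brauer} we have $L(\rho,s)=A(s)/B(s)$, where $A$ and $B$ are products, possibly empty, of the $L(\psi_j,s)$. Let $a$, $b$ and $\mu$ be the coefficient sequences of $A$, $B$ and $1/B$, and write $\lambda=\lambda_\rho$. All four are bounded by the divisor function $\tau_D$. We use the subscripts $\leq$ and $>$ for the restrictions of a sequence to $n\leq U$ and to $n>U$.

Let $\beta=b\star\mu_{>}$, which is supported on $n>U$. Its Dirichlet series is $1-B(s)\sum_{n\leq U}\mu(n)n^{-s}$. Since $\lambda\star b=a$, we have
$$\lambda\star\beta=\lambda-\mu_{\leq}\star a,\qquad\lambda_{\leq}\star\beta=\lambda_{\leq}-\lambda_{\leq}\star\mu_{\leq}\star b.$$
Subtracting one relation from the other gives
\begin{equation}\label{vaughan}
\lambda=\lambda_{\leq}+\mu_{\leq}\star a-\lambda_{\leq}\star\mu_{\leq}\star b+\lambda_{>}\star\beta.
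\end{equation}
We multiply by $K(n)$ and sum over $n\leq N$. By Proposition \ref{typeII} the last term contributes $\lesssim Ny^{-\kappa/4}$.

Each of the other three terms gives a sum of the form
$$\sum_{\substack{n_0n_1\cdots n_J\leq N\\ n_0\leq U^2}}\xi(n_0)a_1(n_1)\cdots a_J(n_J)K(n_0n_1\cdots n_J),$$
where $0\leq J\leq D$, $\xi(n_0)\lesssim1$, and each $a_i$ is the coefficient sequence of one of the $L(\psi_j,s)$. By \eqref{params}, the terms with $n_1,\dots,n_J\leq Y_0$ contribute
$$\lesssim U^2Y_0^D=y^{3D^2+6}=q^{\theta/2}\leq Nq^{-\theta/2}.$$
We group the other terms according to the least $i\geq 1$ with $n_i>Y_0$, and write $m$ for the product of all the variables except $n_i$. By Proposition \ref{typeI}, each group contributes
$$\lesssim\sum_{m\leq N/Y_0}\Bigl|\sum_{Y_0<n\leq N/m}a_i(n)K(mn)\Bigr|\lesssim\sum_{m\leq N}\frac Nm\,y^{-\kappa/2}\lesssim Ny^{-\kappa/2}.$$
Since $y^{\kappa/4}=q^\eta$ and $\eta\leq\theta/2$, this proves Theorem \ref{short}. \qed

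\section{Proof of Corollary \ref{weightone}}

We assume Theorem \ref{level} for the moment. The uniformity in $f$ comes from the next lemma. Its proof is an instance of explicit Brauer induction; compare \cite{Symonds}.

\begin{lemma}\label{platonic}
An irreducible two dimensional Artin representation $\rho$ has complexity at most $62$.
\end{lemma}

\begin{proof}
The projective image of $\rho$ is dihedral, $A_4$, $S_4$ or $A_5$. In the first case $\rho$ is induced from a character of a quadratic field.

In the other cases we may take $\rho$ unitary. Its projective image is then the rotation group of a regular tetrahedron, octahedron or icosahedron inscribed in the sphere $\mathbf P^1(\Cc)$. Let $\Omega_0,\Omega_1,\Omega_2\subset\mathbf P^1(\Cc)$ be the radial projections of the vertices, of the midpoints of the edges and of the centres of the faces. Each $\Omega_i$ is a single Galois orbit of lines in $\Cc^2$. Hence the natural representation $\pi_i$ on the abstract direct sum $\bigoplus_{\ell\in\Omega_i}\ell$ is induced from a character of a number field of degree $|\Omega_i|$.

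We claim that for every $g\in\mathrm{Gal}(\ov\Qq/\Qq)$,
$$\tr\rho(g)=\tr\pi_0(g)-\tr\pi_1(g)+\tr\pi_2(g).$$
If $\rho(g)$ is scalar, this is Euler's formula $|\Omega_0|-|\Omega_1|+|\Omega_2|=2$. Otherwise $g$ fixes exactly two lines, the endpoints of its axis of rotation, and acts on them by the two eigenvalues of $\rho(g)$. There are two possibilities. Either both endpoints lie in $\Omega_0\cup\Omega_2$, and the right hand side is the sum of the eigenvalues. Or both lie in $\Omega_1$, in which case the rotation is a half-turn, the eigenvalues are opposite, and both sides vanish.

This proves the claim. Finally, $|\Omega_0|+|\Omega_1|+|\Omega_2|$ is $14$, $26$ or $62$.
\end{proof}

Suppose first that $f$ is a normalized newform. By Deligne and Serre \cite[Thms. 4.1, 4.6]{DS}, $L(f,s)=L(\rho,s)$ for an irreducible two dimensional Artin representation $\rho$. Each twist $\rho\otimes\chi$ is again attached to a cuspidal newform of weight one, so its $L$-function is entire. By Lemma \ref{platonic}, Theorem \ref{level} applies with $\delta(2,62)$.

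In general $f$ is a linear combination of forms $f_0(lz)$, where $f_0$ is a newform and $l\mid M$. Such a form contributes nothing if $(l,q)>1$. Otherwise it contributes the sum of $\lambda_{f_0}(n)$ over $n\leq X/l$ with $n\equiv a\bar l\bmod q$. We take $\delta=\delta(2,62)/2$. The hypotheses of Theorem \ref{level} then hold with $X/l$ in place of $X$ as soon as $X$ is large in terms of $M$, and the corollary follows. \qed

\section{Proof of Theorem \ref{level}}

Let $\eta=\eta(D,1/4)$ be given by Theorem \ref{short}, and set
$$\delta=\frac{\eta}{3(d+1)(d+5)},\qquad Z=X^{2\delta}.$$
We may assume that $X$ is large. In this section $A\lesssim B$ means that $A\ll_{\rho,D,\eps}X^\eps B$ for every $\eps>0$.

\subsection{Reduction to primitive characters}
Let $V$ be a smooth function with values in $[0,1]$, supported in $[1/Z,1+1/Z]$, equal to $1$ on $[2/Z,1]$, and such that $V^{(j)}\ll_jZ^j$. Replacing the condition $n\leq X$ by the weight $V(n/X)$ introduces an error $\lesssim X/(Zq)+1$, which is acceptable. It therefore suffices to prove that
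\begin{equation}\label{smoothgoal}
S:=\sum_{n\equiv a\bmod q}\lambda_\rho(n)V\Bigl(\frac nX\Bigr)\lesssim\frac{X^{1-2\delta}}q.
\end{equation}

We detect the congruence by characters modulo $q$. Let $C_\rho$ be the conductor of $\rho$. As $q$ is squarefree, each character modulo $q$ is induced by a unique product $\xi\chi$ of primitive characters, where the conductor of $\xi$ divides $(q,C_\rho)$, and the conductor $r$ of $\chi$ divides $q$ and is coprime to $C_\rho$.

The representation $\sigma=\rho\otimes\xi$ belongs to a finite set depending only on $\rho$, and its conductor $C_\sigma$ is coprime to $r$. Therefore $L(\sigma\otimes\chi,s)=\sum_n\lambda_\sigma(n)\chi(n)n^{-s}$. Removing the Euler factors at the primes dividing $q/r$, we find that
$$\sum_{(n,q)=1}\frac{\lambda_\rho(n)\xi(n)\chi(n)}{n^s}=L(\sigma\otimes\chi,s)\sum_{l\mid(q/r)^d}\frac{\nu(l)\chi(l)}{l^s}.$$
Here $\nu$ depends only on $\sigma$ and $q/r$, and $\sum_l|\nu(l)|\leq2^{d\omega(q)}$. Consequently
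\begin{equation}\label{StoT}
S\lesssim\frac1q\max|T|,\qquad T=\sideset{}{^\star}\sum_{\chi\bmod r}\ov\chi(b)\sum_{n\geq1}\lambda_\sigma(n)\chi(n)V\Bigl(\frac nY\Bigr).
\end{equation}
The star restricts the sum to primitive characters. The maximum is over $\sigma$ and $r$ as above, $b$ coprime to $r$, and $Xq^{-d}\leq Y\leq X$.

\subsection{The dual sum}
Put $Q=C_\sigma r^d$, and let $g(\chi)$ be the Gauss sum of $\chi$. For $\chi(-1)=\pm1$, the functional equation reads
$$L(\sigma\otimes\chi,s)=w_\pm\,\chi(C_\sigma)\frac{g(\chi)^d}{r^{d/2}}\,Q^{1/2-s}G_\pm(s)L(\ov\sigma\otimes\ov\chi,1-s).$$
Here $w_\pm$ has modulus $1$ and depends only on $\sigma$, $r$ and the sign. This follows from the behaviour of local constants under unramified twists \cite[(3.4.6)]{Tate}. Moreover
$$G_\pm(s)=\prod_{j=1}^d\frac{\Gamma_\Rr(1-s+\epsilon_j)}{\Gamma_\Rr(s+\epsilon_j)},\qquad\Gamma_\Rr(s)=\pi^{-s/2}\Gamma(s/2),$$
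with $\epsilon_j\in\{0,1\}$ depending only on $\sigma$ and the sign.

The function $L(\sigma\otimes\chi,s)$ is entire by hypothesis, and has finite order by \eqref{brauer}. By the Phragm\'en--Lindel\"of principle it grows at most polynomially in vertical strips. Mellin inversion and a shift of the contour to $\Re s=-1$ therefore give
$$\sum_{n\geq1}\lambda_\sigma(n)\chi(n)V\Bigl(\frac nY\Bigr)=w_\pm\,\chi(C_\sigma)\frac{g(\chi)^d}{r^{d/2}}\frac{Y}{Q^{1/2}}\sum_{n\geq1}\lambda_{\ov\sigma}(n)\ov\chi(n)V_\pm\Bigl(\frac n{N_0}\Bigr),$$
where $N_0=Q/Y$ and
$$V_\pm(x)=\frac1{2\pi i}\int_{(-1)}\widetilde V(s)G_\pm(s)x^{s-1}\,ds,\qquad\widetilde V(s)=\int_0^\infty V(x)x^{s-1}\,dx.$$

On any fixed vertical line, integration by parts gives $\widetilde V(s)\ll_AZ^{1+|\Re s|}(1+|s|/Z)^{-A}$ for all $A\geq 0$. The function $G_\pm$ is holomorphic for $\Re s<1$, and is $O_B((1+|s|)^{dB})$ on the line $\Re s=1-B$. Moving the contour to that line, we obtain
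\begin{equation}\label{Vbound}
|V_\pm(x)|+|xV_\pm'(x)|\ll_BZ^4\Bigl(\frac{Z^{d+1}}x\Bigr)^B\qquad\text{for every }B>0.
\end{equation}

We now sum over $\chi$. Define
$$K^\star(u;r)=r^{-(d+1)/2}\sideset{}{^\star}\sum_{\chi\bmod r}\ov\chi(u)g(\chi)^d.$$
Detecting the parity of $\chi$ by $\frac12(1\pm\chi(-1))$, we get
\begin{equation}\label{TtoE}
T\ll\frac{Yr^{1/2}}{Q^{1/2}}\max_{\pm,\ (u,r)=1}|E|,\qquad E=\sum_{n\geq1}\lambda_{\ov\sigma}(n)K^\star(un;r)V_\pm\Bigl(\frac n{N_0}\Bigr).
\end{equation}

If $\chi=\prod_{p\mid r}\chi_p$, then $g(\chi)=\prod_{p\mid r}\chi_p(r/p)g(\chi_p)$. Hence
$$K^\star(u;r)=\prod_{p\mid r}K^\star\bigl(u\,\ov{(r/p)}^{\,d};p\bigr).$$
For a prime $p$ we have $K^\star(0;p)=0$, and orthogonality of characters gives
$$K^\star(u;p)=\Bigl(1-\frac1p\Bigr)\Kl_d(u;p)-\frac{(-1)^d}{p^{(d+1)/2}}\qquad(u\in\Fp^\times).$$
Thus the local factors of $n\mapsto K^\star(un;r)$ satisfy \eqref{Kp}. In particular $K^\star(un;r)\lesssim1$.

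\subsection{The case $r\leq X^{1/(d+1)}$}
We bound $E$ term by term, using \eqref{Vbound} with $B=1+\eps$. This gives $E\lesssim Z^{d+5}N_0$. Since $YN_0=Q$, we deduce from \eqref{TtoE} that
$$T\lesssim Z^{d+5}r^{(d+1)/2}\leq X^{1/2+2(d+5)\delta}\leq X^{1-2\delta}.$$

\subsection{The case $r>X^{1/(d+1)}$}
Every prime factor of $r$ is now at most $X^\delta\leq r^{(d+1)\delta}\leq r^\eta$. Also $\ov\sigma$ has complexity at most $D$. Put
$$R(x)=\sum_{n\leq x}\lambda_{\ov\sigma}(n)K^\star(un;r).$$
Theorem \ref{short} gives $R(x)\ll x^{1+\eps}r^{-\eta}$ for $x\geq r^{1/4}$, and trivially $R(x)\lesssim r^{1/4}$ for smaller $x$. By partial summation,
$$|E|\leq\int_1^\infty|R(x)|\,\Bigl|\frac x{N_0}V_\pm'\Bigl(\frac x{N_0}\Bigr)\Bigr|\frac{dx}x.$$
We use \eqref{Vbound} with $B=1+2\eps$ for $x\geq r^{1/4}$, and with $B=\eps$ for $x<r^{1/4}$. This yields
$$E\lesssim Z^{d+5}\bigl(N_0r^{-\eta}+r^{1/4}\bigr).$$

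We insert this in \eqref{TtoE}. Since $Y\leq X$, $Q\geq r^2$ and $\eta\leq1/4$, we obtain
$$T\lesssim Z^{d+5}\bigl(r^{(d+1)/2}+X\bigr)r^{-\eta}.$$
We have $r^{(d+1)/2}\leq q^{(d+1)/2}\leq X^{1+(d+1)\delta/2}$ and $r^{-\eta}\leq X^{-3(d+5)\delta}$. Therefore
$$T\lesssim X^{1-(d+9)\delta/2}\leq X^{1-2\delta}.$$

In both cases $T\lesssim X^{1-2\delta}$. By \eqref{StoT} this proves \eqref{smoothgoal}, and with it Theorem \ref{level}. \qed

\end{document}
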